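\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem*{dupA}{Theorem A}
\newtheorem*{dupB}{Corollary B}
\newtheorem*{dupC}{Theorem C}
\newtheorem*{dupD}{Theorem D}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calt}{\mathcal{T}}
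\newcommand{\tF}{\mathsf{F}}
\newcommand{\FP}{\mathsf{FP}}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\hG}{\widehat{\Gamma}}

\title{Irreducible lattices with simple fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq1$ we construct a torsion-free irreducible uniform lattice which maps onto the integers with a kernel that is simple and of type $\tF_n$, but not of type $\FP_{n+1}$. In particular, the properties $\tF_n$ are separated by simple groups of finite cohomological dimension. The lattices act on the product of a tree and the universal cover of a Salvetti complex, and we show that in such products $n=\infty$ is impossible. We also prove a conjecture of Hughes on the first cohomology of irreducible lattices and answer his fibring question for products of two trees.
\end{abstract}

\maketitle

\section{Introduction}

A discrete cocompact subgroup of a locally compact group is called a \emph{uniform lattice}. When the ambient group is a product, the interesting lattices are the \emph{irreducible} ones: those in which no finite-index subgroup is a direct product of two infinite groups. In the classical setting, irreducibility leaves almost no room for normal subgroups \cite{Margulis}.

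\begin{thm}[Margulis]\label{thm.Margulis}
An irreducible lattice in a connected semisimple Lie group with trivial centre, no compact factors and real rank at least $2$ has no infinite proper quotient.
\end{thm}

Burger--Mozes \cite{BM2} and Bader--Shalom \cite{BS} proved versions of this theorem for products of trees and of more general locally compact groups, under hypotheses on the closures of the projections. Without such hypotheses, an irreducible lattice in a product of $\mathrm{CAT}(0)$ spaces may map onto $\ZZ$. Call a group \emph{$\tF_n$-fibred} if it maps onto $\ZZ$ with kernel, the \emph{fibre}, of type $\tF_n$, that is, having a classifying space with finite $n$-skeleton. The group \emph{fibres over the circle} if the fibre has a finite classifying space.

Hughes \cite[Question~1.2]{Hughes} asked whether a weak form of Theorem~\ref{thm.Margulis} survives: must an $\tF_n$-fibred uniform lattice in a product be reducible? He proved that it must in the product of a tree and a Euclidean space. He also found irreducible lattices in $\mathrm{PSL}_2(\RR)\times S_L$ that fibre over the circle, where $S_L$ is the automorphism group of the universal cover of a Salvetti complex. Those lattices are obtained by lifting an arithmetic lattice through infinite covers. They therefore meet the factor $S_L$ in an infinite normal subgroup, and they have many infinite quotients. It is natural to suspect that this is what allows them to fibre.

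\begin{question}\label{Q.main}
Can a uniform lattice with injective projections be $\tF_n$-fibred for arbitrarily large $n$? Can the fibre be simple, so that the map to $\ZZ$ is the only exception to the conclusion of Theorem~\ref{thm.Margulis}?
\end{question}

Our main theorem answers both parts positively.

\begin{dupA}
For every $n\geq1$ there are a finite flag complex $L$, a regular tree $\calt$ and a torsion-free irreducible uniform lattice $\Gamma=N\rtimes\ZZ$ in $S_L\times\Aut(\calt)$ such that $N$ is simple and of type $\tF_n$, but not of type $\FP_{n+1}$. Both projections of $\Gamma$ are injective, and every proper quotient of $\Gamma$ is cyclic.
\end{dupA}

The fibres are a new kind of simple group.

\begin{dupB}
For every $n\geq 1$ there is a simple group of finite cohomological dimension which is of type $\tF_n$ but not of type $\FP_{n+1}$. It acts freely on a locally finite $\mathrm{CAT}(0)$ cube complex of dimension $\lfloor 3n/2\rfloor+3$, and its outer automorphism group is infinite.
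\end{dupB}

The first simple groups of type $\tF_n$ but not $\tF_{n+1}$ for all $n$ were constructed by Skipper--Witzel--Zaremsky \cite{SWZ}. Further examples are due to Belk--Zaremsky \cite{BZ}, and homological versions to Llosa Isenrich--Schesler--Wu \cite{LSW}. All of these are relatives of Thompson's groups; they contain torsion and free abelian groups of infinite rank. Fournier-Facio--Sun \cite{FS} constructed finitely generated simple groups of every finite dimension at least $3$, but these are not finitely presented. The finitely presented simple groups in the literature whose cohomological dimension is known have dimension $2$ or $\infty$ (see \cite[\S7]{AL}), and a finitely presented group of dimension $2$ is of type $\FP_\infty$. Thus Corollary~B is new for every $n\geq2$.

One cannot take $n=\infty$ in Theorem~A. In these products, injectivity of the projections does prevent fibring over the circle.

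\begin{dupC}
Let $L$ be a finite flag complex of dimension $d-1\geq0$, and let $\calt$ be a locally finite leafless cocompact tree which is not a line. If a uniform lattice $\Gamma<S_L\times\Aut(\calt)$ projects injectively to $\Aut(\calt)$, then no finite-index subgroup of $\Gamma$ maps onto $\ZZ$ with kernel of type $\FP_{d+1}(\QQ)$.
\end{dupC}

We also settle two problems left open in \cite{Hughes}. An irreducible lattice in a product of two trees can be $\tF_1$-fibred (Proposition~\ref{prop.trees}), and \cite[Conjecture~1.3]{Hughes} is true.

\begin{dupD}
Let $G$ be the product of the isometry groups of finitely many irreducible symmetric spaces of non-compact type. Let $X$ be an irreducible locally finite $\mathrm{CAT}(0)$ polyhedral complex on which $\Aut(X)$ acts cocompactly and minimally. Every irreducible uniform lattice $\Gamma$ in $G\times\Isom(\EE^r)\times\Aut(X)$ satisfies $H^1(\Gamma;\ZZ)\cong H^1(X/\Gamma;\ZZ)$.
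\end{dupD}

\subsection{Relation to earlier constructions}
We describe our lattices by finite automata, as Glasner--Mozes \cite{GM} do for products of trees. Automorphisms that depend on the position in a finite cover are familiar from density theorems for commensurators, such as \cite{KT}. Our complex $L$ is built from a Kneser graph, because such graphs have automorphisms fixing the star of a vertex. Amir--Lazarovich \cite{AL} use this feature of odd graphs to construct simple lattices. Our proof of simplicity follows the scheme of Caprace's appendix to \cite{Radu}, with the theorem of Creutz--Shalom \cite{CS} and an embedded simple lattice as inputs. The comparison of the fibre with a Bestvina--Brady group is taken from \cite{Hughes}.

Two things are new. The first is an automaton which preserves a height function but identifies all the Artin generators in every proper quotient. The second is the proof that the resulting group acts faithfully on the tree, which works in any dimension.

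\subsection{Questions}
We do not know whether Theorem~C extends to all products.

\begin{question}
Is there a uniform lattice in a product of two unbounded proper minimal $\mathrm{CAT}(0)$ spaces which has injective projections and fibres over the circle with simple fibre?
\end{question}

\begin{question}
Can a simple fibre of an irreducible uniform lattice be of type $\FP_2$ without being finitely presented?
\end{question}

\section{Preliminaries}

\subsection{Salvetti complexes}
Let $L$ be a finite flag complex with vertex set $V$, whose elements we call \emph{letters}. The right-angled Artin group $A_L$ is generated by $V$, with adjacent letters commuting. Write $\widetilde X_L$ for the universal cover of its Salvetti complex, and $S_L$ for the group of cubical automorphisms of $\widetilde X_L$. The vertex set of $\widetilde X_L$ is $A_L$.

Edges are always directed, and $\bar e$ is the reverse of $e$. An \emph{edge at $x$} runs from $x$ to $xv^{\pm1}$ for some $v\in V$, its \emph{label}. It is \emph{positive} if it ends at $xv$. Two edges are \emph{parallel} if they cross the same hyperplane in the same direction. The \emph{side} $\Sigma(e)$ of $e$ is the set of initial vertices of edges parallel to $e$. If $e$ is an edge at $x$ with label $v$, then $\Sigma(e)$ is the coset through $x$ of the subgroup generated by the letters adjacent to $v$.

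Let $h\colon\widetilde X_L\to\RR$ be the function which is affine on cubes, vanishes at $1$, and increases by one along positive edges. Its restriction to $A_L$ is a homomorphism, whose kernel is the Bestvina--Brady group $\BB_L$.

\subsection{Finiteness properties}
A group is of type $\FP_k(R)$ if the trivial module $R$ has a projective resolution over the group ring which is finitely generated up to degree $k$. We omit $R$ when $R=\ZZ$. Type $\tF_1$ is the same as type $\FP_1$, and for $k\geq2$ type $\tF_k$ is the same as finite presentability together with type $\FP_k$.

\begin{thm}[Bestvina--Brady \cite{BB}]\label{thm.BB}
The group $\BB_L$ is of type $\FP_k(R)$ if and only if $\widetilde H_i(L;R)=0$ for all $i<k$. It is finitely presented if and only if $L$ is simply connected.
\end{thm}

\begin{thm}[Brown \cite{Brown}]\label{thm.Brown}
Let a group $H$ act cellularly on a contractible complex with cell stabilisers of type $\tF_\infty$. Let $X_1\subseteq X_2\subseteq\cdots$ be an exhaustion by invariant cocompact subcomplexes. Then $H$ is of type $\FP_k(R)$ if and only if, for all $i<k$ and all $r$, the map $\widetilde H_i(X_r;R)\to\widetilde H_i(X_s;R)$ is zero for some $s\geq r$. If $H$ is finitely generated, then it is finitely presented if and only if the same condition holds for $\pi_1$.
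\end{thm}

\subsection{Groups acting on trees}
We use three results as black boxes.

\begin{thm}[{Burger--Mozes \cite[Propositions~3.2.1 and~3.3.1]{BM1}}]\label{thm.BM}
Let $G$ be a closed, non-discrete, vertex-transitive group of automorphisms of the $d$-regular tree, where $d\geq6$. Suppose that a vertex stabiliser acts on the adjacent vertices as $\Alt(d)$. Then the subgroup $G^+$ preserving the bipartition of the tree is simple.
\end{thm}

\begin{thm}[{Creutz--Shalom \cite[Theorem~1.1]{CS}}]\label{thm.CS}
Let $G$ be a compactly generated second countable locally compact group which is not a compact extension of an abelian group. Let $\Lambda<G$ be a uniform lattice, and let $N<G$ be a dense subgroup containing and commensurating $\Lambda$. Suppose that every closed normal non-cocompact subgroup of $G$ meets $N$ in a finite group. Then every infinite normal subgroup of $N$ contains a finite-index subgroup of $\Lambda$.
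\end{thm}

\begin{thm}[{Radu \cite[Theorem~III and \S3.1]{Radu}}]\label{thm.Radu}
There is a square complex $Z$ with infinite simple fundamental group and the following form. Its four vertices are the corners of a rectangle. There are five \emph{horizontal} edges along the top and five along the bottom, and there are four \emph{vertical} edges on the left and four on the right. Every square runs once around the rectangle. Every pair consisting of a vertical edge and a horizontal edge lies in exactly one square.
\end{thm}

Given a vertical edge $f$ and a horizontal edge $e$ of $Z$, we write $f(e)$ for the edge opposite $e$, and $f|e$ for the edge opposite $f$, in the square containing both.

\section{Lattices in Salvetti complexes and trees}\label{sec.construction}

\subsection{The plan}
We first explain how an automaton over $L$ gives a group $\hG$ acting simply transitively on the vertices of $\widetilde X_L\times\calt$. We then choose $L$ and write down an automaton with three kinds of active states. \emph{Counters} will make the action on $\calt$ faithful (Section~\ref{sec.faithful}). \emph{Reflections} will identify the generators of $A_L$ in quotients of $\hG$. The \emph{vertical states} will embed the simple group $\pi_1Z$. Finally we mix the states, so that the local action on $\calt$ is alternating and Theorems~\ref{thm.BM} and~\ref{thm.CS} apply (Section~\ref{sec.fibres}).

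\subsection{From an automaton to a lattice}
Write $A=A_L$ and $X=\widetilde X_L$. An \emph{automaton} over $L$ is a finite set $C$ of \emph{states}, with an \emph{output} $c(v)\in V$ and a \emph{transition} $c|v\in C$ for each $c\in C$ and $v\in V$, subject to the following axioms.
\begin{enumerate}[(A1)]
\item Each map $v\mapsto c(v)$ is an automorphism of $L$ of order at most two, and each map $c\mapsto c|v$ is a permutation of $C$.
\item We have $c|c(v)=c|v$.
\item If $u$ and $v$ are adjacent, then $(c|u)(v)=c(v)$ and $(c|u)|v=(c|v)|u$.
\end{enumerate}
The transitions extend to a right action $(c,x)\mapsto c|x$ of $A$ on $C$.

\begin{prop}\label{prop.lattice}
Suppose that $A$ acts transitively on $C$ and that $|C|\geq3$. Let $\calt$ be the $|C|$-regular tree. There is a group $\hG\leq S_L\times\Aut(\calt)$, generated by $A$ and involutions $c\in C$, which acts simply transitively on the vertices of $X\times\calt$ and has the following properties.
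\begin{enumerate}
\item The relation $c\cdot v=c(v)\cdot(c|v)$ holds for all $c\in C$ and $v\in V$.
\item The group $A$ is the stabiliser of a vertex $o\in\calt$. The neighbours of $o$ are the vertices $c\cdot o$, and $x^{-1}c\cdot o=(c|x)\cdot o$ for $x\in A$.
\item The stabiliser $F$ of $1\in X$ is the free product of the groups $\langle c\rangle$, $c\in C$.
\item The group $A$ acts on $X$ by left multiplication. The element $c$ sends the edge from $x$ to $xv$ to a positive edge with label $(c|x)(v)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Y$ be the cover of the Salvetti complex with vertex set $C$ and an edge $(c,v)$ from $c$ to $c|v$ for each $c$ and $v$. By (A1) and (A2), the rule $(c,v)\mapsto(c,c(v))$ defines an automorphism $\iota$ of the $1$-skeleton of $Y$ with $\iota^2=1$ which fixes every vertex. By (A3) it preserves squares, and since links are flag it extends to $Y$.

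For $c\in C$, lift $\iota$ along the covering $X\to Y$, $x\mapsto c|x$, to an automorphism $x\mapsto c(x)$ of $X$ fixing $1$. Then
\[c(xy)=c(x)\cdot(c|x)(y),\qquad c(c(x))=x,\qquad c|c(x)=c|x.\]
Fix $c_0\in C$ and let $A_0$ be its stabiliser in $A$. The map $x\mapsto c_0(x)$ restricts to an automorphism of $A_0$. Let a group $\langle\sigma\rangle$ of order two act on $A_0$ by this automorphism, and put
\[\hG=A\ast_{A_0}\bigl(A_0\rtimes\langle\sigma\rangle\bigr).\]
The Bass--Serre tree is the subdivision of $\calt$, and $A$ is the stabiliser of a vertex $o$. The group $\hG$ also acts on $X$, with $A$ acting by left multiplication and $\sigma$ by $x\mapsto c_0(x)$. Since $A$ is simply transitive on the vertices of $X$, the group $\hG$ is simply transitive on the vertices of $X\times\calt$.

Identify the state $c=c_0|x$ with the element $c_0(x)^{-1}\sigma x$ of $\hG$. This element is unchanged if $x$ is multiplied on the left by an element of $A_0$, so it is well defined. Replacing $x$ by $c_0(x)$ inverts it, so it is an involution. It acts on $X$ by $y\mapsto c(y)$, which gives (4). It satisfies $cy=c(y)(c|y)$ for all $y\in A$, which gives (1). Taking $y=c(x)$ gives $x^{-1}c=(c|x)y^{-1}$, and (2) follows. Finally, $F$ is simply transitive on the vertices of $\calt$ and the involutions $c\in F$ invert the edges at $o$. This gives (3).
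\end{proof}

\subsection{The flag complex}\label{sec.L}
Fix $m\geq7$. A \emph{type} is a two-element subset of $\{1,\dots,m\}$. Two types \emph{clash} if they intersect; in particular, every type clashes with itself. Let $V$ consist of the pairs $(i,a)$, where $i$ is a type and $1\leq a\leq10$, and let $V_i$ be the set of ten letters of type $i$. From now until the end of Section~\ref{sec.fibres}, $L$ is the flag complex on $V$ in which two letters are adjacent if and only if their types do not clash.

The type of an edge of $X$ is the type of its label. Two edges at a vertex have the same type if and only if they have the same side. They have clashing types if and only if they do not span a square. Hence every automorphism of $X$ preserves both relations.

\subsection{The automaton}
Let $C$ consist of the following states. Unless stated otherwise, $c(v)=v$ and $c|v=c$.
\begin{enumerate}[(a)]
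\item A \emph{reflection} $r_b$ for each $2\leq b\leq m$. Its output is $r_b((i,a))=(\tau_b(i),a)$, where $\tau_b$ is the transposition of $1$ and $b$.
\item A \emph{counter} $c=(S,\alpha,k)$ for each choice of the following data: an element $k\in\ZZ/7$, a non-empty set $S\subseteq V_i$, and an involution $\alpha\in\Sym(V)$ supported in $V_j$, where $i$ and $j$ clash and $\alpha(S)=S$. We put $c(v)=\alpha(v)$ if $k=0$, and $c|v=(S,\alpha,k+1)$ if $v\in S$.
\item Eight \emph{vertical states}, namely the vertical edges $f$ of $Z$. We identify $V_{\{2,3\}}$ with the set of horizontal edges of $Z$. For these letters $e$, the output $f(e)$ and the transition $f|e$ are as defined after Theorem~\ref{thm.Radu}.
\item \emph{Idle states}, more numerous than all the other states together.
\end{enumerate}
Axioms (A1) and (A2) are immediate. So is (A3), once one notes that a letter which changes a state is never adjacent to a letter moved by the outputs in that family. Each letter acts on $C$ as an even permutation: it induces $7$-cycles on the counters, and either the identity or a product of four transpositions on the vertical states.

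We now mix the states. For $2\leq b\leq m$, let $W_b$ be the set of letters whose type is equal to or disjoint from $\{1,b\}$. Let $C_b$ consist of $r_b$, the idle states, the counters $(S,\alpha,3)$ with $S\cap W_b=\emptyset$ and, if $b=2$, the vertical states. Then
\begin{equation}\label{eq.inert}
c(v)=v\quad\text{and}\quad c|v=c\qquad\text{for all }c\in C_b,\ v\in W_b.
\end{equation}
Every counter $(S,\alpha,3)$ lies in some $C_b$, because for every type $i$ there is a type $\{1,b\}\neq i$ meeting $i$. Put $C^*=\bigcup_bC_b$.

Choose distinct letters $s_b,s_b'\in V_{\{1,b\}}$. \emph{Redefine} their transitions on $C_b$ to be two permutations generating $\Alt(C_b)$, and change nothing else. From now on $C$ has these new transitions. Note that the transitions of a counter $(S,\alpha,k)$ are unchanged if $k\neq3$, and that its transitions by letters of $S$ are unchanged for every $k$.

\begin{lemma}\label{lem.alt}
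The result is an automaton, and $A$ acts on $C$ as $\Alt(C)$.
\end{lemma}

\begin{proof}
By \eqref{eq.inert} the transitions are still permutations, so (A1) holds. If the transition $c|s$ was changed, then $c(s)=s$, so (A2) holds.

For (A3), the types $\{1,b\}$ clash pairwise. It therefore suffices to consider a letter $s\in\{s_b,s_b'\}$ and an adjacent letter $v$, whose transitions were not changed. We have $v\in W_b$. So $v$ fixes $C_b$ pointwise, and hence commutes with the new permutation $s$. Also $(c|s)(v)=v=c(v)$ for $c\in C_b$. The remaining instances of (A3) involve no new transition.

Every letter still acts as an even permutation. On $C\setminus C_b$ the letters $s_b$ and $s_b'$ only shift counters, so they commute there. The commutator subgroup of $\langle s_b,s_b'\rangle$ thus acts as $\Alt(C_b)$ and fixes every other state. The sets $C_b$ share the idle states, so the image of $A$ contains $\Alt(C^*)$. A state outside $C^*$ is a counter $(S,\alpha,k)$, and a power of a letter of $S$ carries it into $C^*$. So the translates of $C^*$ cover $C$. They intersect pairwise because $|C^*|>|C|/2$. Hence the image of $A$ is $\Alt(C)$.
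\end{proof}

Let $\hG$, $\calt$ and $F$ be given by Proposition~\ref{prop.lattice}. Since $X$ is connected and locally finite, $F$ is commensurated in $\hG$.

\section{Faithfulness on the tree}\label{sec.faithful}

An element of $\hG$ acting trivially on $\calt$ would have an axis in $X$ fixed by a finite-index subgroup of $F$. We exclude this by moving edges arbitrarily far along the axis. The counters provide the single step.

\begin{lemma}\label{lem.local}
Let $f$ be an edge of $X$ from $q$ to $p$. Let $e\neq\bar f$ be an edge at $p$ whose type clashes with that of $f$. There is a subgroup $B\leq\hG$ with the following properties.
\begin{enumerate}
\item The group $B$ fixes every edge at $q$. It also fixes every edge at $q'$ whenever $q'\neq p$ is joined to $q$ by an edge of the same type as $f$.
\item It fixes $\Sigma(e)$ pointwise, and it fixes every edge at $p$ whose type is not that of $e$.
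\item The permutation group that it induces on the edges at $p$ is perfect and moves $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement is invariant under $\hG$, so we may assume that $p=1$. We may also assume that $e$ and $f$ have different labels. Indeed, if both have label $v$, then they form the path $v^{-1},1,v$ in one direction or the other. Choose a letter $w\neq v$ of the same type. The counter $(\{v,w\},(v\;w),0)$ fixes the edge from $v^{-1}$ to $1$, and sends the edge from $1$ to $v$ to an edge labelled $w$.

Let $v\in V_i$ be the label of $f$, and let $j$ be the type of $e$. For an involution $\alpha\in\Alt(V_j\setminus\{v\})$, write $c_k=(\{v\},\alpha,k)$, and consider the element $c_0\in F$. Suppose that $c_0$ fixes a vertex $x$ and that $c_0|x=c_k$ with $k\neq3$. Then $c_0|xv^{\pm1}=c_{k\pm1}$, and $c_0|xw^{\pm1}=c_k$ for every letter $w\neq v$. Moreover $c_l(v)=v$ for all $l$. So, by Proposition~\ref{prop.lattice}(4), the element $c_0$ acts on the edges at $x$ by applying $\alpha$ to their labels if $k=0$, and trivially otherwise.

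At $p$ we have $k=0$. In particular $c_0$ fixes $f$, and so it fixes $q$. At $q$ we have $k=\pm1$, and at each vertex $q'$ as in (1) we have $k\in\{\pm1,\pm2\}$. Thus $c_0$ satisfies (1). The side $\Sigma(e)$ is the subgroup generated by the letters whose type is disjoint from $j$. None of these letters has type $i$ or $j$, so $c_0$ fixes $\Sigma(e)$ pointwise and satisfies (2).

Let $B$ be generated by the elements $c_0$ as $\alpha$ varies. It acts on the edges at $p$ through $\Alt(V_j\setminus\{v\})$, which gives (3).
\end{proof}

We propagate this step using subnormal subgroups and the familiar double commutator trick. Our convention is $[a,b]=aba^{-1}b^{-1}$.

\begin{prop}\label{prop.faithful}
The group $\hG$ acts faithfully on $\calt$.
\end{prop}

\begin{proof}
The kernel $K$ of the action lies in $A$, so $K\cap F=1$. Suppose that $1\neq w\in K$. After conjugating in $A$ we may assume that $w$ is cyclically reduced. Then $www\cdots$ labels a geodesic edge ray $\rho$ starting at $1$. If $g\in F\cap w^{-1}Fw$, then $[w,g]\in K\cap F=1$. Hence some finite-index subgroup $F_0\leq F$ centralises $w$ and fixes the segment of $\rho$ from $1$ to $w$. It follows that $F_0$ fixes all of $\rho$.

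Let $e_1$ be the first edge of $\rho$. Let $e_{s+1}$ be the first edge of $\rho$ after $e_s$ whose type clashes with that of $e_s$; it exists because $\rho$ is periodic. Let $p_s$ be the initial vertex of $e_s$, and put $\Sigma_s=\Sigma(e_s)$. The labels occurring between $e_s$ and $e_{s+1}$ are adjacent to the label of $e_s$. So there is an edge $f_s$ parallel to $e_s$ which ends at $p_{s+1}$. Let $q_s\in\Sigma_s$ be its initial vertex. Since $\rho$ crosses no hyperplane twice, $e_{s+1}\neq\bar f_s$. Choose also an edge $f_0$, from a vertex $q_0$ to $p_1=1$, which has the same type as $e_1$ and satisfies $e_1\neq\bar f_0$.

For $s\geq1$, let $\Omega_s$ be the set of edges at $p_s$, other than $\bar f_{s-1}$, that have the same type as $e_s$. Let $\Omega_s'$ be the set of their parallel copies at $q_s$. Thus $e_s\in\Omega_s$ and $f_s\in\Omega'_s$. Define subgroups of $\hG$ as follows.
\begin{itemize}
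\item $U_s$ is the setwise stabiliser of $\Omega_s'$. It fixes $q_s$.
\item $D_s$ consists of the elements that fix $\Sigma_s$ pointwise, fix every edge at $p_s$ outside $\Omega_s$, and fix every edge at $q_{s-1}$.
\item $H_s=D_1\cap\dots\cap D_s$.
\end{itemize}
Observe that $D_s\leq U_s$ and $D_{s+1}\leq U_s$. Also, the group $B$ that Lemma~\ref{lem.local} gives for the pair $(f_{s-1},e_s)$ lies in $D_s$.

\begin{claim}\label{claim.subnormal}
The group $H_s$ is subnormal in $U_s$.
\end{claim}

\begin{proof}[Proof of Claim]
The group $U_s$ preserves $\Sigma_s$, which is the side of every edge of $\Omega_s'$. So the pointwise stabiliser $U'$ of $\Sigma_s$ in $U_s$ is normal in $U_s$. The group $U'$ fixes $p_s$ and preserves $\Omega_s$. So its subgroup $U''$ fixing every edge at $p_s$ outside $\Omega_s$ is normal in $U'$. The group $U''$ fixes $\bar f_{s-1}$, and hence $q_{s-1}$, and $D_s$ is the kernel of its action on the edges at $q_{s-1}$. Thus $D_s$ is subnormal in $U_s$. This settles the case $s=1$.

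Suppose that $H_s$ is subnormal in $U_s$. As $D_{s+1}\leq U_s$, the group $H_{s+1}=H_s\cap D_{s+1}$ is subnormal in $D_{s+1}$, and hence in $U_{s+1}$.
\end{proof}

\begin{claim}\label{claim.moves}
The group $H_s$ does not fix $e_s$.
\end{claim}

\begin{proof}[Proof of Claim]
For $s=1$ this follows from Lemma~\ref{lem.local}. Suppose that $g\in H_s$ moves $e_s$. Since $g$ fixes $\Sigma_s$ pointwise, it also moves $f_s$, and so it moves $p_{s+1}$.

Let $\Xi$ be the set of all edges at the terminal vertices of the edges in $\Omega_s'$. The group $U_s$ acts on $\Xi$. Let $B\leq D_{s+1}$ be given by Lemma~\ref{lem.local} for the pair $(f_s,e_{s+1})$, and let $\overline B$ be its image in $\Sym(\Xi)$. Then $\overline B$ is perfect, is supported on the edges at $p_{s+1}$, and moves $e_{s+1}$. Its conjugate by $g$ is supported on the edges at $gp_{s+1}\neq p_{s+1}$.

By Claim~\ref{claim.subnormal} there is a series $H_s=N_l\trianglelefteq\dots\trianglelefteq N_0=U_s$. We show by induction on $k$ that the image of $N_k\cap D_{s+1}$ in $\Sym(\Xi)$ contains $\overline B$. This is clear for $k=0$. Let $b,b'\in N_k\cap D_{s+1}$ have images in $\overline B$, and put
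\[y=gb^{-1}g^{-1}b.\]
Since $g\in N_{k+1}\trianglelefteq N_k$, we have $y\in N_{k+1}$. The element $y$ fixes every edge at $q_s$, and it acts on the edges at $p_{s+1}$ as $b$ does. So it fixes $q_s$ and $p_{s+1}$ and preserves $\Omega_{s+1}$ and $\Sigma_{s+1}$. Hence it normalises $D_{s+1}$, and therefore $[y,b']\in N_{k+1}\cap D_{s+1}$. By disjointness of supports, $[y,b']$ acts on $\Xi$ as $[b,b']$ does. Since $\overline B$ is perfect, the induction is complete.

For $k=l$ we find that $H_{s+1}=H_s\cap D_{s+1}$ moves $e_{s+1}$.
\end{proof}

The group $H_s$ fixes $p_1=1$, so it lies in $F$. For $k<s$ it fixes $f_k$ and $p_k$, and hence it fixes $e_k$. By Claim~\ref{claim.moves}, the stabilisers in $F$ of the tuples $(e_1,\dots,e_s)$ form an infinite strictly decreasing chain. All of them contain the finite-index subgroup $F_0$, which is a contradiction.
\end{proof}

\section{Simple fibres}\label{sec.fibres}

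\subsection{Simplicity}
The group $\hG$ preserves the set of positive edges of $X$, so it changes $h$ by constants. This defines a homomorphism $\varphi\colon\hG\to\ZZ$ which sends letters to $1$ and states to $0$. The action on the bipartition of $\calt$ defines $\varepsilon\colon\hG\to\ZZ/2$, which sends letters to $0$ and states to $1$. Put
\[\Gamma=\ker\varepsilon,\qquad N=\Gamma\cap\ker\varphi,\qquad F^+=\Gamma\cap F.\]
Then $\Gamma=N\rtimes\ZZ$, and $F^+$ is a finitely generated free subgroup of $N$. An element of $\Gamma$ that stabilises a cube of $X$ fixes the lowest vertex of that cube. So the cell stabilisers of $\Gamma$ in $X$ are conjugate to finite-index subgroups of $F^+$. As every element of finite order stabilises a cube, $\Gamma$ is torsion-free.

Orient the horizontal edges of $Z$ rightwards and the vertical edges upwards. The square with left edge $f$ and bottom edge $e$ gives the relation $f\cdot f(e)=e\cdot(f|e)$. This relation holds in $\hG$ by Proposition~\ref{prop.lattice}(1) and (A2). Reading the edges of a loop therefore defines a homomorphism $\pi_1Z\to N$. Let $\Delta$ be its image. If $f\neq f'$ are left edges, then $\Delta$ contains $ff'$, an element of infinite order in $F^+$. So $\Delta$ is simple and $\Delta\cap F^+$ is infinite.

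\begin{lemma}\label{lem.closure}
The normal closure $P$ of $\Delta$ in $\hG$ is $N$.
\end{lemma}

\begin{proof}
Call two states equivalent if they have the same image in $\hG/P$. For $c\in C_b$ and $s\in\{s_b,s_b'\}$ we have $c|s=s^{-1}cs$ in $\hG$. So the restriction of our equivalence relation to $C_b$ is invariant under the primitive group $\Alt(C_b)$. It is therefore either equality or the universal relation. Distinct left edges of $Z$ are equivalent, so the relation is universal on $C_2$. In particular all idle states are equivalent, so it is universal on every $C_b$. Thus all states in $C^*$ have the same image $\zeta$.

Every letter conjugates an idle state to a state in $C^*$, so $\zeta$ commutes with the image of $A$. For $v\in S$ and $k\neq0$ we have $(S,\alpha,k+1)=v^{-1}(S,\alpha,k)v$. So every counter is conjugate under $A$ to a counter $(S,\alpha,3)\in C^*$. Hence every state maps to $\zeta$.

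Proposition~\ref{prop.lattice}(1) now shows that $v$ and $c(v)$ have the same image for all $c$ and $v$. The outputs of the reflections generate a group that is transitive on types. The outputs of the counters include all transpositions of each $V_j$. So all letters have the same image $t$. Thus $\hG/P$ is generated by commuting elements $t$ and $\zeta$ with $\zeta^2=1$. The map $(\varphi,\varepsilon)$ sends them to $(1,0)$ and $(0,1)$ in $\ZZ\times\ZZ/2$, so it is injective on $\hG/P$.
\end{proof}

\begin{prop}\label{prop.simple}
The group $N$ is simple, and its centraliser in $\Gamma$ is trivial.
\end{prop}

\begin{proof}
By Proposition~\ref{prop.faithful} we may regard $\hG$ as a subgroup of $\Aut(\calt)$. Its closure $G$ is vertex-transitive. It is non-discrete, because the infinite group $A$ fixes $o$. By Lemma~\ref{lem.alt} and Theorem~\ref{thm.BM}, the group $G^+$ is simple. The closure of $N$ is a non-trivial normal subgroup of $G^+$, so $N$ is dense in $G^+$. Distinct vertices of $\calt$ have distinct stabilisers in $G^+$. Hence $G^+$, and therefore $N$, has trivial centraliser in $\Aut(\calt)$.

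The group $F^+$ is a uniform lattice in $G^+$, and $N$ contains and commensurates it. The group $G^+$ is compactly generated, non-compact, non-abelian and simple, so Theorem~\ref{thm.CS} applies. Let $M$ be a non-trivial normal subgroup of $N$. It is infinite, since $N$ is torsion-free, so it contains a finite-index subgroup of $F^+$.

Let $\gamma\in\hG$. As $F^+$ is commensurated in $\hG$, the group $M$ contains a finite-index subgroup of $\gamma F^+\gamma^{-1}$. So $M$ meets the simple subgroup $\gamma\Delta\gamma^{-1}\leq N$ non-trivially, and therefore contains it. By Lemma~\ref{lem.closure} we have $M=N$.
\end{proof}

\subsection{Finiteness properties}

\begin{lemma}\label{lem.compare}
The group $N$ is of type $\FP_k(R)$, respectively $\tF_k$, if and only if $\BB_L$ is.
\end{lemma}

\begin{proof}
Let $X_r$ be the union of the cubes of $X$ on which $|h|\leq r$. Both $N$ and its subgroup $\BB_L$ preserve each $X_r$ and act cocompactly on it. In both cases the cell stabilisers are finitely generated free groups. Apply Theorem~\ref{thm.Brown} to the two actions, with the same filtration.
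\end{proof}

Let $M_m$ be the \emph{matching complex}: its simplices are the sets of pairwise disjoint types. Put $\nu_m=\lfloor(m+1)/3\rfloor-1$. The complex $M_m$ is $(\nu_m-1)$-connected \cite{BLVZ,Bouc}. If $m\geq7$ and $m\equiv1\pmod3$, then $H_{\nu_m}(M_m;\ZZ)\cong\ZZ/3$ \cite{Bouc}. Both results are recalled in \cite[\S1]{SW}.

\begin{lemma}\label{lem.L}
If $m=3n+4$, then $L$ is $(n-1)$-connected and $H_n(L;\ZZ)\cong\ZZ/3$.
\end{lemma}

\begin{proof}
We have $\nu_m=n$. The complex $L$ is an \emph{inflation} of $M_m$: each vertex has been replaced by ten copies. By \cite[Theorem~6.2]{BWW}, an inflation of a connected complex is homotopy equivalent to the wedge of that complex with copies of the $s$-fold suspensions of the links of its simplices with $s\geq1$ vertices. Here such a link is $M_{m-2s}$. Its $s$-fold suspension is $(\nu_{m-2s}+s-1)$-connected, and
\[\nu_{m-2s}+s-1=n-2+\left\lfloor\frac{s+5}{3}\right\rfloor\geq n.\]
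So every summand other than $M_m$ is $n$-connected.
\end{proof}

We can now assemble the main theorem.

\begin{thmx}\label{thmx.A}
For every $n\geq1$ there are a finite flag complex $L$, a regular tree $\calt$ and a torsion-free irreducible uniform lattice $\Gamma=N\rtimes\ZZ$ in $S_L\times\Aut(\calt)$ such that $N$ is simple and of type $\tF_n$, but not of type $\FP_{n+1}$. Both projections of $\Gamma$ are injective, and every proper quotient of $\Gamma$ is cyclic.
\end{thmx}

\begin{proof}
Take $m=3n+4$ in the construction above. The group $\Gamma$ is a torsion-free uniform lattice, and $N$ is simple by Proposition~\ref{prop.simple}. The finiteness properties of $N$ follow from Lemmas~\ref{lem.compare} and~\ref{lem.L} and Theorem~\ref{thm.BB}.

Let $\Gamma'\leq\Gamma$ have finite index. It contains $N$, since $N$ is infinite and simple. A normal subgroup of $\Gamma'$ either contains $N$ or centralises it, and in the second case it is trivial by Proposition~\ref{prop.simple}. So $\Gamma'$ is not a non-trivial direct product, and $\Gamma$ is irreducible. Taking $\Gamma'=\Gamma$ shows that every proper quotient of $\Gamma$ is cyclic. It also shows that $\Gamma$ acts faithfully on $X$, because $N$ acts non-trivially. The action on $\calt$ is faithful by Proposition~\ref{prop.faithful}.
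\end{proof}

\begin{corx}
For every $n\geq 1$ there is a simple group of finite cohomological dimension which is of type $\tF_n$ but not of type $\FP_{n+1}$. It acts freely on a locally finite $\mathrm{CAT}(0)$ cube complex of dimension $\lfloor 3n/2\rfloor+3$, and its outer automorphism group is infinite.
\end{corx}

\begin{proof}
The group $N$ is torsion-free and acts properly, hence freely, on $X\times\calt$. This complex has dimension $\lfloor m/2\rfloor+1=\lfloor3n/2\rfloor+3$. Since $N$ has trivial centraliser in $\Gamma$, the quotient $\Gamma/N\cong\ZZ$ embeds in $\Out(N)$.
\end{proof}

\begin{remark}
By Lemma~\ref{lem.L}, the group $N$ is of type $\FP_{n+1}(R)$ exactly when $3$ is invertible in $R$. For example, $n=1$ gives a simple fibre which is of type $\FP_2(\QQ)$ and is not finitely presented.
\end{remark}

\section{Fibring in other products}

\subsection{An obstruction to fibring over the circle}
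In this subsection $L$ is arbitrary. Call two distinct letters \emph{twins} if they have the same link in $L$. Every letter in our construction has twins, and this cannot be avoided.

\begin{thmx}
Let $L$ be a finite flag complex of dimension $d-1\geq0$, and let $\calt$ be a locally finite leafless cocompact tree which is not a line. If a uniform lattice $\Gamma<S_L\times\Aut(\calt)$ projects injectively to $\Aut(\calt)$, then no finite-index subgroup of $\Gamma$ maps onto $\ZZ$ with kernel of type $\FP_{d+1}(\QQ)$.
\end{thmx}

\begin{proof}
Suppose that a letter $v$ has no twin, and let $\ell\subseteq\widetilde X_L$ be the line through the powers of $v$. At each vertex of $\ell$, the two edges along $\ell$ span squares with the same edges, and no third edge shares this property. So an automorphism sending one edge of $\ell$ to an edge of $\ell$ preserves $\ell$. In particular, the stabiliser $\Lambda\leq\Gamma$ of an edge of $\ell$ fixes $\ell$ pointwise. By cocompactness, some $\gamma\in\Gamma$ translates $\ell$ non-trivially, and $\gamma$ normalises $\Lambda$.

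The group $\Lambda$ acts properly and cocompactly on $\calt$. So it has a characteristic finite-index subgroup $\Lambda_0$ acting freely. The element $\gamma$ induces an automorphism of the finite graph $\calt/\Lambda_0$. Hence some power $\gamma^k$ with $k\geq1$ acts on $\calt$ as an element $\lambda\in\Lambda_0$. Then $\lambda^{-1}\gamma^k$ is trivial on $\calt$ and translates $\ell$, contrary to our hypothesis. So every letter has a twin.

The letters of a top-dimensional simplex, together with one twin of each, generate a direct product of $d$ free groups of rank two. So $\widetilde X_L\times\calt$ has a subcomplex which is the product of $\calt$ and $d$ four-valent trees. Each of these trees carries a non-zero square-summable $1$-cycle. The product of these cycles is a non-zero square-summable cycle in the top dimension $d+1$. Therefore the $\ell^2$-Betti number $b^{(2)}_{d+1}$ is positive for $\Gamma$ and all its finite-index subgroups.

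On the other hand, a group of type $\FP_{d+1}(\QQ)$ has finite $\ell^2$-Betti numbers up to degree $d+1$. An extension with such a kernel and quotient $\ZZ$ has $b^{(2)}_{d+1}=0$ by \cite[Theorem~7.2]{Luck}.
\end{proof}

\subsection{Products of two trees}

\begin{prop}\label{prop.trees}
There is a torsion-free irreducible uniform lattice in a product of two regular trees which is $\tF_1$-fibred.
\end{prop}

\begin{proof}
Let $Y$ be the one-vertex square complex with an oriented loop for each edge of $Z$, and a square $f\cdot e=f(e)\cdot(f|e)$ for each vertical $f$ and horizontal $e$. The two edges at any specified corner determine such a square uniquely. So the link of $Y$ is complete bipartite, and $\pi_1Y$ acts freely and cocompactly on a product of two regular trees.

The natural map $Z\to Y$ is locally injective, hence a local isometry. So $\pi_1Y$ contains the infinite simple group $\pi_1Z$. It is therefore not residually finite, whereas a reducible lattice is virtually a product of free groups.

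Sending every generator to $1$ defines a map $\pi_1Y\to\ZZ$. The ascending and descending links of the associated height function are complete bipartite graphs, so they are connected. By Bestvina--Brady Morse theory \cite[Theorem~4.1]{BB}, the kernel is finitely generated.
\end{proof}

\subsection{First cohomology}
Let $Y_1,\dots,Y_k$ be irreducible symmetric spaces of non-compact type, and put $G=\prod_i\Isom(Y_i)$. Let $X$ be an irreducible locally finite $\mathrm{CAT}(0)$ polyhedral complex on which $\Aut(X)$ acts cocompactly and minimally. We use two properties of an irreducible uniform lattice $\Gamma$ in $G\times\Isom(\EE^r)\times\Aut(X)$. Its projection to each $\Isom(Y_i)$ is non-discrete, and its linear action on $\RR^r$ fixes no non-zero vector. See \cite[\S2.2]{Hughes} and \cite[Theorem~4.2]{CM}.

The proof below rests on the invariance of harmonic forms under commensurators. For lattices with dense projections, compare Shalom's extension theorem for characters \cite{Shalom}.

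\begin{thmx}
With $G$ and $X$ as above, every irreducible uniform lattice $\Gamma$ in $G\times\Isom(\EE^r)\times\Aut(X)$ satisfies $H^1(\Gamma;\ZZ)\cong H^1(X/\Gamma;\ZZ)$.
\end{thmx}

\begin{proof}
By Armstrong's theorem \cite{Armstrong}, $\pi_1(X/\Gamma)$ is the quotient of $\Gamma$ by the subgroup generated by the point stabilisers. So it suffices to show that every homomorphism $\varphi\colon\Gamma\to\RR$ vanishes on the stabiliser $\Lambda$ of a point of $X$.

The group $\Lambda$ is commensurated in $\Gamma$. It acts properly and cocompactly on $W=\EE^r\times Y_1\times\dots\times Y_k$. By Hodge theory on the orbifold $W/\Lambda$, there is a unique $\Lambda$-invariant harmonic $1$-form $\omega$ on $W$ with periods $\varphi|_\Lambda$. The same uniqueness holds for finite-index subgroups of $\Lambda$. Let $\gamma\in\Gamma$. Since $\varphi$ is invariant under conjugation, $\gamma^*\omega$ and $\omega$ have the same periods on $\Lambda\cap\gamma^{-1}\Lambda\gamma$. So $\omega$ is $\Gamma$-invariant.

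Write $\omega=\omega_0+\omega_1+\dots+\omega_k$ according to the factors of $W$. The splitting of the tangent bundle is parallel, so each $\omega_i$ is harmonic. Being $\Lambda$-invariant, it is closed, and hence it is pulled back from its own factor. Each $\omega_i$ is also $\Gamma$-invariant.

The form $\omega_0$ is bounded and harmonic on $\EE^r$, so it has constant coefficients. It gives a $\Gamma$-fixed vector, and therefore vanishes. For $i\geq1$, the form $\omega_i$ is invariant under the closure $H_i$ of the projection of $\Gamma$ to $\Isom(Y_i)$. This closure is non-discrete and has finite covolume. By the Borel density theorem its Lie algebra is a non-zero ideal, so $H_i$ contains the identity component of $\Isom(Y_i)$. That component preserves no non-zero $1$-form on $Y_i$. Hence $\omega=0$ and $\varphi|_\Lambda=0$.
\end{proof}

\end{document}
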